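# The critical scaling for higher order nonlocal phase transitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact weight at which the squared first variation of the $s$-fractional Allen–Cahn energy contributes to the $\Gamma$-limit. At that weight we compute the limit at $C^2$ sets, for every $s\in(0,1]$ and in every dimension. The new term is the Willmore energy if $s\ge1/2$, and the squared $L^2$ norm of the fractional mean curvature if $s<1/2$.

## 1. Results

Let $d\ge2$, $m=d-1$, $0<s\le1$, and let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain. Let $W\in C^3(\mathbb R)$ be even and nonnegative, with $\{W=0\}=\{\pm1\}$ and $W''(\pm1)>0$. For $s<1$, let $K(h)=\gamma_{d,s}|h|^{-d-2s}$ be the kernel of $(-\Delta)^s$. Put
$$\alpha=1\ \ (s<\tfrac12),\qquad \alpha=|\log\varepsilon|^{-1}\ \ (s=\tfrac12),\qquad \alpha=\varepsilon^{2s-1}\ \ (s>\tfrac12),\qquad \tau=\varepsilon^{2s}/\alpha,$$
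$$F_\varepsilon(u,\Omega)=\frac\alpha4\iint_{(\Omega^c\times\Omega^c)^c}|u(x)-u(y)|^2K(x-y)+\frac1\tau\int_\Omega W(u).$$
For $s=1$ the first term is $\frac\varepsilon2\int_\Omega|\nabla u|^2$. Define
$$f[u]=\alpha(-\Delta)^su+\frac{W'(u)}\tau,\qquad \mathcal W_\varepsilon(u,\Omega)=\frac1\varepsilon\int_\Omega f[u]^2 .$$
For a weight $\mathsf b=\mathsf b(\varepsilon)>0$, let
$$\mathcal G^{\mathsf b}_\varepsilon(u,\Omega)=\mathsf b\int_\Omega\big((-\Delta)^su+\varepsilon^{-2s}W'(u)\big)^2=\frac{\varepsilon\mathsf b}{\alpha^2}\,\mathcal W_\varepsilon(u,\Omega).$$
A function is *admissible* if it takes values in $[-1,1]$, as in [3], and is $C^2$ in $\Omega$. Convergence is in $L^1_{\rm loc}(\mathbb R^d)$, and $\chi_E=1_E-1_{E^c}$.

By Modica–Mortola and Savin–Valdinoci [3], $F_\varepsilon$ $\Gamma$-converges to
$$P(E,\Omega)=c_\star\operatorname{Per}(E,\Omega)\quad(s\ge\tfrac12),\qquad P(E,\Omega)=2\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}K(x-y)\quad(s<\tfrac12).$$

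### Previous results

To my knowledge, the best results on $F_\varepsilon+\mathcal G_\varepsilon^{\mathsf b}$ are the following.

* For $s<3/4$ and $\mathsf b=1$, Chan, Dipierro, Freguglia, Inversi and Valdinoci [1] proved that the $\Gamma$-limit is $P$.
* For $3/4<s<1$ with $\mathsf b=\varepsilon^{4s-3}$, and for $s=3/4$ with $\mathsf b=|\log\varepsilon|^{-1}$, Chan, Freguglia and Inversi [2] proved an upper bound $P+\kappa_\star\int H^2$. They asked whether it is sharp. No curvature lower bound was known for any $s<1$.
* For $s=1$ and $\mathsf b=\varepsilon$, the problem is the modified De Giorgi conjecture. The upper bound is due to Bellettini and Paolini [4]. Röger and Schätzle [5] proved the lower bound for $d\le3$. The case $d\ge4$ is listed as open in [1,2].

### New results

Let $w$ be the increasing solution of $(-\partial_{zz})^sw+W'(w)=0$ with $w(0)=0$ and $w(\pm\infty)=\pm1$. Put $a_\star=\int_{\mathbb R}(w')^2$. For a bounded open set $E$ with $C^2$ boundary $\Sigma$, the first variation of $P$ is
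$$\mathsf H=c_\star H\quad(s\ge\tfrac12),\qquad \mathsf H(x)=-2\,\mathrm{p.v.}\!\int\chi_E(y)K(x-y)\,dy\quad(s<\tfrac12).$$
Here $H$ is the sum of the principal curvatures, positive for balls.

**Theorem 1.** *Let $d\ge2$ and $s\in(0,1]$, and let $E$ be a bounded open set with $C^2$ boundary $\Sigma$.*

*(a) If $u_\varepsilon\to\chi_E$ are admissible and $F_\varepsilon(u_\varepsilon,\Omega)$ is bounded, then*
$$\liminf_{\varepsilon\to0}\mathcal W_\varepsilon(u_\varepsilon,\Omega)\ge\frac1{a_\star}\int_{\Sigma\cap\Omega}\mathsf H^2\,d\mathcal H^m .$$
*For $s=1$ and $W=(1-t^2)^2$, this holds for all $u_\varepsilon\in W^{2,2}_{\rm loc}(\Omega)$, without the constraint $|u_\varepsilon|\le1$.*

*(b) If $s\ge1/2$, assume $\mathcal H^m(\Sigma\cap\partial\Omega)=0$. There are admissible $u_\varepsilon\to\chi_E$ with*
$$F_\varepsilon(u_\varepsilon,\Omega)\to P(E,\Omega),\qquad \limsup_{\varepsilon\to0}\mathcal W_\varepsilon(u_\varepsilon,\Omega)\le\frac1{a_\star}\int_{\Sigma\cap\overline\Omega}\mathsf H^2\,d\mathcal H^m .$$

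**Corollary 2.** *Suppose $\varepsilon\mathsf b/\alpha^2\to\Lambda\in[0,\infty]$.*

1. *If $\Lambda=0$, then $F_\varepsilon+\mathcal G^{\mathsf b}_\varepsilon$ $\Gamma$-converges to $P$ at every Borel set.*
2. *If $0<\Lambda<\infty$, the $\Gamma$-limit at each bounded $C^2$ set with $\mathcal H^m(\Sigma\cap\partial\Omega)=0$ is $P(E,\Omega)+\frac\Lambda{a_\star}\int_{\Sigma\cap\Omega}\mathsf H^2$.*
3. *If $\Lambda=\infty$, the $\Gamma$-limit is $+\infty$ at each bounded $C^2$ set with $\mathsf H\not\equiv0$ on $\Sigma\cap\Omega$.*

Parts 2 and 3 follow directly from Theorem 1 and [3]. Part 1 follows from Theorem 1(b), from [3], and from the density in energy of bounded smooth sets, transversal to $\partial\Omega$ when $s\ge1/2$ (see [1, Lemma 2.1 and §4.1]).

The main theorem of [1] is the case $\mathsf b=1$, $s<3/4$ of part 1. The exact threshold for $\mathsf b$ is $\varepsilon^{-1}$ if $s<1/2$, $\varepsilon^{-1}|\log\varepsilon|^{-2}$ if $s=1/2$, and $\varepsilon^{4s-3}$ if $s>1/2$.

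The question in [2] has a negative answer. At $s=3/4$ the weight of [2] produces no curvature term. For $3/4<s<1$ the correct constant is $c_\star^2/a_\star<\kappa_\star$ (see §3). For $s=1$ we have $c_\star=a_\star$, and Theorem 1 gives the modified De Giorgi conjecture in every dimension. As in [5], the critical limit is not identified at nonsmooth sets.

### Method

To prove (a), we replace $u_\varepsilon$ by a one-sided minimizer lying above it, with nearly the same upper bound on its first variation. We show that the replacement consists of well-separated planar layers, up to negligible mass. This avoids any Modica inequality or diffuse monotonicity formula.

Lemma 6 is a one-sided relative of the comparison with translates used by Cinti, Serra and Valdinoci [7]. Lemma 11 uses the projection approach to Michael–Simon inequalities (Almgren; see [10]) and Allard's constancy argument [8].

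## 2. Conventions and standard facts

We work along sequences $\varepsilon\to0$, take subsequences freely, and usually omit the index. We write $\delta_hv=v(\cdot+h)-v$, and $\omega$ is a standard radial mollifier supported in the unit ball. The energy density is
$$e(v)=\frac\alpha4\int|\delta_hv|^2K(h)\,dh+\frac{W(v)}\tau,$$
with the usual meaning if $s=1$. We modify $W$ outside $[-1,1]$ so that $0<c\le W''\le C$ there.

Fix $\beta\in C^2_b(\mathbb R^d)$ with the sign of $\chi_E$, equal to the signed distance near $\Sigma$ and bounded away from zero elsewhere. Put $N=\nabla\beta$.

**The profile** ([6]; see also [1, §2.2]). Every monotone solution joining $-1$ to $1$ is a translate of $w$. Moreover $w'>0$ and $w'+|zw''|\le C(1+|z|)^{-1-2s}$. Under the hypothesis of Theorem 1(b), $F_\varepsilon(w(\beta/\varepsilon),\Omega)\to P(E,\Omega)$ [1,2,3].

For $s\ge1/2$, $c_\star$ is the limiting energy per unit area of a flat layer. If $1/2<s<1$, stationarity under dilations gives
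$$D:=\frac{\gamma_{1,s}}4\iint\frac{|w(a)-w(b)|^2}{|a-b|^{1+2s}}=\frac{c_\star}{2s},\qquad \int W(w)=c_\star-D. \tag{1}$$
If $s=1/2$, put $D=c_\star=2/\pi$.

**Interior estimates.** For $0\le a<b+2s$ and $b\ge0$,
$$\|U\|_{C^a(B_1)}\le C\big(\|U\|_{L^\infty(\mathbb R^d)}+\|(-\Delta)^sU\|_{C^b(B_2)}\big),$$
where $C^0$ may be read as $L^\infty$. A family $v$ is *tame* in an open set if it is bounded in $L^\infty(\mathbb R^d)$ and $\varepsilon|\nabla v|+\varepsilon^2|D^2v|$ is uniformly bounded on compact subsets.

**Difference estimates.** Let $s<1$ and $Q\Subset Q'$. If $|v|\le C$ and $\varepsilon|\nabla v|\le C$ in $Q'$, then for small $h$
$$\int_Q|\delta_hv|^2\le C|h|\min\Big(1,\frac{|h|}\varepsilon\Big)\int_{Q'}|\nabla v|,\qquad \alpha\int_0^1t^{-2s}\min\Big(1,\frac t\varepsilon\Big)dt\le C. \tag{2}$$

**Inner variations.** For $s<1$ and $X\in C_c^1$ supported where $v$ is $C^2$,
$$-\int f[v]\nabla v\cdot X=\frac\alpha4\iint|\delta_hv|^2\Big[\operatorname{div}X(x)+\operatorname{div}X(x+h)-(d+2s)\frac{h\cdot\delta_hX}{|h|^2}\Big]K(h)+\int\frac{W(v)}\tau\operatorname{div}X. \tag{3}$$
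For $s=1$ the right side is $\int\big(e(v)I-\varepsilon\nabla v\otimes\nabla v\big):\nabla X$.

## 3. The upper bound

Put $u^0=w(\beta/\varepsilon)$, and define the bounded function
$$R=\tfrac12\ \ (s\le\tfrac12),\qquad R=\frac{\gamma_{1,s}}{2(2s-1)c_\star}\,w'*|\cdot|^{1-2s}\ \ (\tfrac12<s<1),\qquad R=\frac{w'}{c_\star}\ \ (s=1).$$
Then $\int Rw'=1$. In the middle case this holds because the double integral in (1) equals $\frac1{s(2s-1)}\iint w'(a)w'(b)|a-b|^{1-2s}$.

The next lemma is a version of the expansions in [1,2].

**Lemma 3.** *We have $|f[u^0]|\le C$. If $x\to x_0\in\Sigma$ and $\beta(x)/\varepsilon\to z$, then $f[u^0](x)\to\mathsf H(x_0)R(z)$.*

*Proof.* Away from $\Sigma$, the decay of $w$ gives $f[u^0]=O(\alpha)$. If $s=1$, then $f[u^0]=-w'(\beta/\varepsilon)\Delta\beta$ near $\Sigma$, and we are done.

Let $s<1$ and let $x$ be near $\Sigma$. Choose coordinates with $N(x)=e_d$, and write $\beta(x+y)=\beta(x)+y_d-Q(y)$. Then $|Q|\le C|y|^2$. As $x\to x_0$ and $y\to0$, we have $Q=\frac12\sum_{i<d}k_iy_i^2+o(|y|^2)$, where the $k_i$ are the principal curvatures. Since the flat layer solves the equation,
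$$f[u^0](x)=\alpha\int\Big[w\Big(\frac{\beta(x)+y_d}\varepsilon\Big)-w\Big(\frac{\beta(x)+y_d-Q(y)}\varepsilon\Big)\Big]K(y)\,dy .$$
On a shell $t\le|y|\le2t\le1$, bound $Q$ by $\pm Ct^2$, use the monotonicity of $w$, and integrate first in $y_d$. The shell contributes at most $C\alpha t^{1-2s}\min(1,t/\varepsilon)$. The uniform bound follows from (2). The same estimate justifies the following limits.

* If $s<1/2$, small shells are negligible. The limit is $\int(\operatorname{sgn}y_d-\chi_E(x_0+y))K(y)\,dy=\mathsf H/2$.
* If $s>1/2$, only shells with $t\sim\varepsilon$ matter. The limit is $\frac12\int w'(z+y_d)\sum k_iy_i^2\,K(y)\,dy$. Now use $\int_{\mathbb R^m}y_1^2K(y',t)\,dy'=\frac{\gamma_{1,s}}{2s-1}|t|^{1-2s}$.
* If $s=1/2$, each shell with $\varepsilon\ll t\ll1$ contributes
$$\alpha\int_{t<|y'|<2t}\sum k_iy_i^2\,K(y',0)\,dy'+o(\alpha)=\frac{\alpha H\log2}\pi+o(\alpha).$$
The sum tends to $H/\pi=\mathsf H/2$. ∎

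For $3/4<s<1$, the constant $\kappa_\star$ of [2] is computed along $u^0$. Fatou's lemma and Cauchy–Schwarz give $\kappa_\star\ge c_\star^2\int R^2>c_\star^2/a_\star$. The last inequality is strict because $R\gtrsim|z|^{1-2s}$ at infinity, so $R$ is not a multiple of $w'$.

*Proof of Theorem 1(b).* Let $\mathcal L=(-\Delta)^s+W''(w)$, so that $\mathcal Lw'=0$. Choose a compact interval $I$ outside which $W''(w)\ge c>0$. Take $\varrho\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $I$, and $\eta\in(0,1)$. For small constants $c_1,c_2>0$ independent of $\eta$,
$$\psi=w'+c_1\eta\quad\text{satisfies}\quad(\mathcal L+\eta\varrho)\psi\ge c_2\eta. \tag{4}$$

In a ball $B\Supset\Omega\cup E$ we solve
$$\tau f[u]+\eta\varrho(\beta/\varepsilon)(u-u^0)=0\ \text{ in }B,\qquad u=u^0\ \text{ outside }B. \tag{5}$$
Blow-ups of $w'(\beta/\varepsilon)$ at scale $\varepsilon$ converge either to a flat copy of $w'$ or to $0$. Hence, for small $\varepsilon$,
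$$\big(\varepsilon^{2s}(-\Delta)^s+W''(u^0)+\eta\varrho(\beta/\varepsilon)\big)\psi(\beta/\varepsilon)\ge c_2\eta/2 .$$
By Lemma 3, the functions $u^0\pm C\tau\eta^{-1}\psi(\beta/\varepsilon)$ are then a supersolution and a subsolution of (5), with $C$ independent of $\eta$. So are the constants $\pm1$. Thus (5) has an admissible solution for which $\phi_\varepsilon:=\eta(u^0-u)/\tau$ satisfies $|\phi_\varepsilon|\le C$. In $B$,
$$f[u]=\varrho(\beta/\varepsilon)\phi_\varepsilon,\qquad \big(\varepsilon^{2s}(-\Delta)^s+W''(u^0)+\eta\varrho(\beta/\varepsilon)+o(1)\big)\phi_\varepsilon=\eta f[u^0].$$

For fixed $\eta$ we have $u-u^0=O(\tau)$ and $\alpha(-\Delta)^s(u-u^0)=O(1)$ in $B$. Hence $\alpha[u-u^0]_{H^s}^2\to0$. Also $\tau^{-1}|W(u)-W(u^0)|\le C_\eta(|W'(u^0)|+\tau)\to0$ in $L^1(\Omega)$. So $F_\varepsilon(u,\Omega)\to P(E,\Omega)$.

By (4), $\mathcal L+\eta\varrho$ is invertible on bounded functions, both on $\mathbb R$ and on $\mathbb R^d$. Indeed, for large $M$, the operator $((-\Delta)^s+M)^{-1}(M-W''(w)-\eta\varrho)$ is a contraction in the norm $\sup|\phi|/\psi$. Let $\phi^\eta$ be the bounded solution of $(\mathcal L+\eta\varrho)\phi^\eta=\eta R$ on $\mathbb R$. Interior estimates and Lemma 3 give
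$$\phi_\varepsilon(x_0+\varepsilon zN(x_0))\to\mathsf H(x_0)\phi^\eta(z)\qquad(x_0\in\Sigma).$$
By dominated convergence in normal coordinates,
$$\limsup\mathcal W_\varepsilon(u,\Omega)\le\int_{\mathbb R}(\varrho\phi^\eta)^2\int_{\Sigma\cap\overline\Omega}\mathsf H^2 .$$

By (4), $|\phi^\eta|\le C$. Testing with $w'$ gives $\int\varrho\phi^\eta w'=1$. As $\eta\to0$, a subsequence of $\phi^\eta$ converges to a bounded solution of $\mathcal L\phi=0$.

Let $a=\max_I\phi/w'$. The maximum principle outside $I$ gives $\phi\le aw'$ on $\mathbb R$, and the strong maximum principle gives $\phi=aw'$. Therefore
$$\int(\varrho\phi^\eta)^2\to\frac{\int\varrho^2(w')^2}{\big(\int\varrho\,(w')^2\big)^2}.$$
Let $\varrho\uparrow1$ and take a diagonal sequence. ∎

## 4. Replacement by one-sided minimizers

We turn to Theorem 1(a). Fix a ball $\mathsf B\Subset\Omega$ of radius at most $1$, and $\eta\in(0,1)$. Pass to a sequence realizing $\liminf\mathcal W_\varepsilon(u_\varepsilon,\mathsf B)$, which we may assume is finite.

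**Lemma 4.** *There are $g\ge0$, with $\tau g$ tame in $\mathbb R^d$, such that*
$$\int g+\varepsilon\int|\nabla g|\le C\varepsilon,\qquad \int g^2\le(1+\eta)\int_{\mathsf B}f[u_\varepsilon]^2, \tag{6}$$
*and functions $u\to\chi_E$, tame in $\mathsf B$, with $F_\varepsilon(u,\mathsf B)\le C$ and $f[u]\le G:=\eta+g$ in $\mathsf B$.*

We call any family $u$ with these four properties in some ball a *subsolution* in that ball. The function $G$ is fixed from now on.

*Proof.* Let $L=\max_{[-1,1]}|W''|$, $M\ge L$, and $A=1+L/M$. Fix an integer $J>1/s$. Starting from $u_0=u_\varepsilon$, solve
$$(\varepsilon^{2s}(-\Delta)^s+M)u_{j+1}=Mu_j-W'(u_j)\ \text{ in }\mathsf B,\qquad u_{j+1}=u_j\ \text{ outside }\mathsf B.$$
The maximum principle gives $|u_j|\le1$. Testing with $u_{j+1}-u_j$ shows that the energy does not increase. By interior estimates, $u:=u_{J+1}$ is tame in $\mathsf B$.

Put $f_j=f[u_j]1_{\mathsf B}$ and $\phi=u_{j+1}-u_j$. In $\mathsf B$,
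$$(\varepsilon^{2s}(-\Delta)^s+M)\phi=-\tau f_j,\qquad \tau|f_{j+1}|\le(M+L)|\phi|.$$
Let $k$ be the probability kernel of $M(\varepsilon^{2s}(-\Delta)^s+M)^{-1}$ on $\mathbb R^d$. By comparison, $M|\phi|\le\tau\,k*|f_j|$. Hence $|f_{j+1}|\le A\,k*|f_j|$ and $u\to\chi_E$. Also $\tau|f_1|\le C$. Set
$$g=A^J\,k^{*J}*(|f_1|-\eta A^{-J})_+ .$$
Then $f[u]\le\eta+g$. The heat kernel formula for $k^{*J}$ gives $\|D^ik^{*J}\|_1\le C\varepsilon^{-i}$ for $i\le2$. Moreover $\int(|f_1|-\eta A^{-J})_+\le C\int f_1^2\le C\varepsilon$. All assertions follow once $M$ is so large that $A^{2J+2}\le1+\eta$. ∎

Let $\mathfrak g$ be a weak limit of $\varepsilon^{-1}g^2dx$, and let $\mathfrak g'$ be its density with respect to $\mathcal H^m\llcorner\Sigma$. We will prove
$$\mathsf H\le2\eta+\sqrt{a_\star\mathfrak g'}\qquad\mathcal H^m\text{-a.e. on }\Sigma\cap\mathsf B. \tag{7}$$

This implies Theorem 1(a). Indeed, using (6) and letting $\eta\to0$, we get $\int_{\Sigma\cap\mathsf B}\mathsf H_+^2\le a_\star\liminf\mathcal W_\varepsilon(u_\varepsilon,\mathsf B)$. The proof applies equally to $-u_\varepsilon$ and $E^c$, which gives the same bound for $\mathsf H_-$. Finally, cover almost all of $\{\mathsf H\ne0\}\cap\Omega$ by disjoint balls in each of which $\mathsf H$ has one sign, and sum.

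Fix a smooth nondecreasing $\Phi$ that equals $0$ on $(-\infty,-\frac12]$ and $1$ on $[\frac12,\infty)$.

**Lemma 5.** *Let $u$ be a subsolution in a ball compactly containing the ball $B$. Let $\bar u\ge u$ be uniformly bounded with $F_\varepsilon(\bar u,B)\le C$, and let $1\le\lambda\le\tau^{-1/2}$. Among functions $v\ge u$ equal to $\bar u$ outside $B$, the functional*
$$J_\lambda(v)=F_\varepsilon(v,B)-\int_BGv+\frac\lambda2\int_B(\Phi(v)-\Phi(u))^2$$
*has a minimizer $v$ that is tame in $B$, uniformly in $\lambda$. It satisfies*
$$f[v]=G-\lambda\Phi'(v)(\Phi(v)-\Phi(u)),\qquad -C\lambda\le f[v]\le G\quad\text{in }B. \tag{8}$$
*For all $v'\ge v$ equal to $v$ outside $B$,*
$$F_\varepsilon(v,B)\le F_\varepsilon(v',B)+C\lambda\int(v'-v). \tag{9}$$

We call $v$ the *replacement*, and write $q=\Phi(v)$.

*Proof.* For $t<u(x)$, replace the zeroth order integrand by its tangent line at $t=u(x)$, and minimize without the constraint. On $\{v<u\}$ the Euler–Lagrange equation gives $\alpha(-\Delta)^s(u-v)=f[u]-G\le0$. Testing with $(u-v)_+$ shows $v\ge u$. Thus $v$ solves the constrained problem and satisfies (8).

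Since $\tau G\le C$, truncation at a fixed large height does not increase $J_\lambda$. So we may take $v$ uniformly bounded. Tameness follows from (8) and interior estimates. Minimality and $G\ge0$ give (9). ∎

## 5. Structure of the replacement

Center $B$ at $0$ and fix $B_{r_0}\Subset B$. For $r_0/2\le\rho<\rho'\le r_0$, put
$$\kappa=\rho'-\rho,\qquad M(\rho)=1+\int_{B_\rho}|\nabla v|,\qquad \theta(t)=\frac{t^{2s}}\alpha\Big(\lambda+\frac1\kappa\Big).$$
Throughout, $\varepsilon$ is small. Constants in Lemmas 6–9 do not depend on $\varepsilon,\rho,\rho'$, nor on $\lambda$ if $s<1$.

For $s<1$, we measure the failure of monotonicity at scale $t$ by
$$\mathfrak n(x,t)=t^{-3d}\int_{|h|\le t}\|(\delta_hv)_+\|_{L^1(B_t(x))}\|(\delta_hv)_-\|_{L^1(B_t(x))}\,dh .$$
For $s=1$, put $\mathfrak n(x,t)=\varepsilon^{4-d}\int_{B_t(x)}\big(|D^2v|^2-|\nabla|\nabla v||^2\big)$.

**Lemma 6.** *For $\varepsilon\le t\le c\kappa$,*
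$$\int_{B_\rho}\mathfrak n(x,t)\,dx\le Ct\,\theta(t)M(\rho').$$
*If $s=1$, the constant may depend on $t/\varepsilon$.*

*Proof.* Let $s<1$. Fix $|h|\le t$, an integer $J$, and $r\in[\rho+\kappa/4,\rho+\kappa/2]$. Let $\psi\ge0$ be tame, equal to $0$ on $B_r$ and to $2\|v\|_\infty$ outside $B_{r+\varepsilon}$. Define $V_0=v$ and
$$v_j=v(\cdot+jh/J)-\psi,\quad V_j=\max(V_{j-1},v_j),\quad \phi_j=V_j-V_{j-1},\quad D_j=V_j-v_j .$$
Then $\phi_j,D_j\ge0$ and $\phi_jD_j=0$. The function $\phi_j$ vanishes outside $B_{r+\varepsilon}$. Since $\phi_j\le|v_j-v_{j-1}|$,
$$\phi_j\le\frac{Ct}{J\varepsilon},\qquad \sum_j\phi_j\le S:=t\int_0^1|\nabla v(\cdot+\sigma h)|\,d\sigma .$$

Expanding the energy at $V_j=v_j+D_j$ gives
$$F_\varepsilon(V_j,B)-F_\varepsilon(V_{j-1},B)\le\int f[v_j]\phi_j-\alpha\iint\phi_j(x)D_j(y)K(x-y)+\frac{C_\varepsilon}{J^2}.$$
By (8), in $B_{r+\varepsilon}$ we have
$$f[v_j]\le G(\cdot+jh/J)+C\alpha\big(\varepsilon+\big||x|-r\big|\big)^{-2s}.$$
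Sum over $j$, and use (9) and $\int g\le C\varepsilon$:
$$\alpha\sum_j\iint\phi_j(x)D_j(y)K(x-y)\le Ct+C\int_{B_{r+\varepsilon}}\Big[\lambda+\alpha\big(\varepsilon+\big||x|-r\big|\big)^{-2s}\Big]S+\frac{C_\varepsilon}J .$$
Since $\alpha\int_{-1}^1(\varepsilon+|z|)^{-2s}dz\le C$, the average of the right side over $r$ is at most $Ct(\lambda+\kappa^{-1})M(\rho')+C_\varepsilon/J$.

Put $a_j^\pm=\max_{0\le i\le j}v(\cdot\pm ih/J)-v$. In $B_{\rho+2t}$ we have $\phi_j=a_j^+-a_{j-1}^+$ and $D_j(\cdot-jh/J)=a_j^-$. Let $\mathcal D=\{(x,y)\in B_{\rho+2t}^2:|x-y|\le3t\}$. Using $K\ge ct^{-d-2s}$ on $B_{4t}$, we obtain
$$\iint_{\mathcal D}\sum_j(a_j^+-a_{j-1}^+)(x)\,a_j^-(y)\le Ct^{d+1}\theta(t)M(\rho')+\frac{C_\varepsilon}J .$$
Add the same inequality for $-h$, with $x$ and $y$ exchanged. By telescoping, the sum of the two integrands is at least
$$a_J^+(x)a_J^-(y)\ge(\delta_hv)_+(x)\,(\delta_hv)_-(y-h).$$
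Let $J\to\infty$ and integrate in $h$ to conclude.

For $s=1$ we use the Sternberg–Zumbrun argument [11]. Minimality gives $\int\varepsilon|\nabla\phi|^2+\varepsilon^{-1}W''(v)\phi^2\ge-C\lambda\int\phi^2$ for compactly supported $\phi\ge0$. Take $\phi=\zeta|\nabla v|$, where $\zeta\in C_c^\infty(B)$ equals $1$ on $B_{r_0}$. Subtract the gradient of (8) tested with $\zeta^2\nabla v$:
$$\varepsilon\int\zeta^2\big(|D^2v|^2-|\nabla|\nabla v||^2\big)\le C\lambda\int_B|\nabla v|^2+\int\zeta^2|\nabla f[v]|\,|\nabla v|\le\frac{C\lambda}\varepsilon .$$
Here we used (6), tameness, and the energy bound, which gives $|\{|v|\le\frac12\}\cap B|\le C\varepsilon$. Fubini's theorem gives the claim. ∎

Put
$$Z_\delta=\{\,\big||v|-1\big|\ge\delta\,\},\qquad n=\nabla v/|\nabla v|,\qquad a=w^{-1}(v).$$
Call $x$ *$L$-regular* if $n(x)$ and $a(x)$ are defined and
$$\big\|\,y\mapsto v(x+\varepsilon y)-w(a(x)+n(x)\cdot y)\big\|_{C^1(B_L)}\le1/L .$$
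Let $\mathrm{Reg}_L$ be the set of these points.

**Lemma 7.** *If $\kappa/\varepsilon$ is large, depending on $\delta$ and $L$, then*
$$|Z_\delta\cap B_\rho|\le C_\delta\,\varepsilon M(\rho'),\qquad |Z_\delta\cap B_\rho\setminus\mathrm{Reg}_L|\le C_{\delta,L}\,\varepsilon\,\theta(\varepsilon)M(\rho').$$

*Proof.* Consider any sequence $\varepsilon\to0$, $\lambda\le\tau^{-1/2}$, $x_\varepsilon\in Z_\delta\cap B_{r_0}$ such that $\tau g(x_\varepsilon+\varepsilon\,\cdot)\to0$ in $L^1_{\rm loc}$. The functions $v(x_\varepsilon+\varepsilon\,\cdot)$ subconverge in $C^2_{\rm loc}$ to a bounded entire solution of $(-\Delta)^sU+W'(U)=0$. The maximum principle gives $|U|\le1$, so $|U(0)|\le1-\delta$.

Let $\psi$ be tame, equal to $1$ on a ball of radius $r\varepsilon$ and to $-\|v\|_\infty$ outside the concentric ball $B^*$ of radius $(r+1)\varepsilon$. On $B^*$,
$$F_\varepsilon(v\wedge\psi)+F_\varepsilon(v\vee\psi)\le F_\varepsilon(v)+F_\varepsilon(\psi).$$
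With (9), this gives $F_\varepsilon(v\wedge\psi,B^*)\le F_\varepsilon(\psi,B^*)+C\lambda|B^*|$. Rescale and use $\lambda\tau\to0$ to get
$$\sup_y\int_{B_r(y)}W(U)=o(r^d)\qquad(r\to\infty). \tag{10}$$
In particular, $U$ is not constant.

Suppose also that $\mathfrak n(x_\varepsilon,r\varepsilon)\to0$ for every $r$. We claim that $U(y)=w(a_0+n_0\cdot y)$ for some $a_0$ and some unit vector $n_0$.

If $s<1$, every $\delta_hU$ has one sign, hence so does every directional derivative. Thus all nonzero values of $\nabla U$ are positively parallel, and $U$ is one-dimensional and monotone. By (10) its limits are $\pm1$, which proves the claim.

If $s=1$, then $\nabla U/|\nabla U|$ is locally constant where defined. So $U$ is one-dimensional by unique continuation. By (10), its first integral $\frac12|\nabla U|^2-W(U)$ vanishes, which again proves the claim.

By contradiction, there are $r,c>0$ depending on $\delta$ such that every $x\in Z_\delta\cap B_{r_0}$ satisfies
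$$\varepsilon^{-d}\int_{B_{r\varepsilon}(x)}(\varepsilon|\nabla v|+\tau g)\ge c .$$
Likewise, with $r,c$ depending also on $L$, every such $x\notin\mathrm{Reg}_L$ satisfies
$$\mathfrak n(x,r\varepsilon)+\varepsilon^{-d}\int_{B_{r\varepsilon}(x)}\tau g\ge c .$$
Integrate in $x$, and use (6), Lemma 6, and $\tau\le\theta(\varepsilon)$. ∎

We now propagate flatness to larger scales. Let $c_0=|\nabla(1_{\{x_d>0\}}*\omega)(0)|$ and $\gamma=1/(2d+8)$.

**Lemma 8.** *Let $p:\mathbb R^d\to[0,1]$ satisfy $|\nabla(p*\omega)(0)|\ge c_0/2$, and put*
$$\xi=\int_{|h|\le1}\|(\delta_hp)_+\|_{L^1(B_{12})}\|(\delta_hp)_-\|_{L^1(B_{12})}\,dh+|\{0<p<1\}\cap B_4| .$$
*Then $\|p-1_\Pi\|_{L^1(B_4)}\le C\xi^\gamma$ for some half-space $\Pi$.*

*Proof.* Let $n_0$ be the direction of $\nabla(p*\omega)(0)$. Take $\sigma\in(0,1)$ and an integer $J\simeq C/\sigma$ with $C$ large. If $|k|\le8$, $k\cdot n_0\ge\sigma$ and $h=k/J$, Taylor's formula gives $\int\omega\,\delta_hp\ge c\sigma^2$. Therefore
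$$\|(\delta_kp)_-\|_{L^1(B_4)}\le J\|(\delta_hp)_-\|_{L^1(B_{12})}\le C\sigma^{-3}\|(\delta_hp)_+\|_{L^1(B_{12})}\|(\delta_hp)_-\|_{L^1(B_{12})}.$$
Integrating in $k$ gives
$$\iint_{x,y\in B_4,\ (y-x)\cdot n_0\ge0}(p(y)-p(x))_-\le C\sigma+C\sigma^{-d-3}\xi .$$
Choose $\Pi=\{x\cdot n_0>t\}$ with $\int_{B_4\setminus\Pi}p=\int_{B_4\cap\Pi}(1-p)=:\mu$. We have $p(x)(1-p(y))\le(p(y)-p(x))_-+1_{\{0<p(x)<1\}}$. Integrating over $x\in B_4\setminus\Pi$ and $y\in B_4\cap\Pi$ gives $\mu^2\le C\sigma+C\sigma^{-d-3}\xi$. Optimize in $\sigma$. ∎

**Lemma 9.** *Let $s<1$ and $\delta,\sigma\in(0,\frac12)$. There is $c=c(\delta,\sigma)>0$ with the following property. If $\varepsilon\le c\ell$, $\ell\le c\kappa$ and $\theta(\ell)\le c$, there is $T\subset Z_\delta\cap B_\rho$ with $|Z_\delta\cap B_\rho\setminus T|\le\sigma\varepsilon M(\rho')$ such that, for all $x\in T$:*

1. *$t^{-d}\int_{B_t}|v(x+y)-w(a(x)+n(x)\cdot y/\varepsilon)|\,dy\le\sigma\min(1,t/\varepsilon)$ for $0<t\le\ell$;*
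2. *$\ell^{-d}\int_{B_\ell}|v(x+y)-\operatorname{sgn}(n(x)\cdot y)|\,dy\le\sigma$;*
3. *$|T\cap B_\ell(x)|\le C_\delta\,\varepsilon\ell^m$.*

*Proof.* We may assume $\sigma$ is small, and prove 1 and 2 with $C\sigma$ in place of $\sigma$. We choose $L$ large and then $c$ small. Take scales $t_j=2^jt_0$ with $L\varepsilon\le t_0<2L\varepsilon$ and $t_J=\ell$. Put
$$\xi(x,t)=\mathfrak n(x,12t)+t^{-d}|Z_\sigma\cap B_{12t}(x)|,\qquad \vartheta_j=\theta(t_j)+\varepsilon/t_j,$$
$$T_0=Z_\delta\cap B_\rho\cap\mathrm{Reg}_{8L},\qquad T_j=\{x\in T_{j-1}:\xi(x,t_j)\le\vartheta_j^{1/2}\},\qquad T=T_J .$$
For each $b>0$, the sum $\sum_j\vartheta_j^b\le C_b(c^b+L^{-b})$ is as small as we wish.

*Flatness.* Let $x\in T_j$ and $\Pi_0=\{n(x)\cdot y>0\}$. We claim that
$$\|q(x+t_i\,\cdot)-1_{\Pi_0}\|_{L^1(B_4)}\le\sigma\qquad(0\le i\le j). \tag{11}$$
For $i=0$, regularity gives the bound $\epsilon_0=C_\delta/L$.

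If (11) holds up to $i-1$, then Lemma 8 applies to $q(x+t_i\,\cdot)$. Since $(\delta_hq)_\pm\le C(\delta_hv)_\pm$, it gives a half-space $\Pi_i$ with error $\epsilon_i=C\vartheta_i^{\gamma/2}$. Compare $\Pi_i$ with $\frac12\Pi_{i-1}$ in $B_2$. Their normals, and their signed distances from the origin, differ by at most $C(\epsilon_{i-1}+\epsilon_i)$. Since $\sum\epsilon_i$ is arbitrarily small, (11) follows by induction.

Now $|v-(2q-1)|\le\sigma+C1_{Z_\sigma}$. Hence (11) gives assertion 2, and also assertion 1 for $t\ge t_0$. For $t\le t_0$, assertion 1 follows from regularity.

*Density.* Let $x,y\in T_j$ with $|x-y|\le2t_j$. Apply (11) at both points, at the first scale with $2t_i\ge|x-y|$. This gives
$$|n(x)-n(y)|\le C\sigma,\qquad |n(x)\cdot(x-y)|\le C\sigma\max(t_0,|x-y|).$$
So two points of $T_j\cap B_{t_j}(x)$ on a line parallel to $n(x)$ are at distance at most $t_0$. Since they are regular and lie in $Z_\delta$, their distance is then at most $C_\delta\varepsilon$. Thus $|T_j\cap B_{t_j}(x)|\le C_\delta\varepsilon t_j^m$, which includes assertion 3.

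*The discarded set.* By the density bound, any ball of radius $t_j$ meets $T_{j-1}$ in measure at most $C_\delta\varepsilon t_j^m$. Also $\xi(x,t)\le C\xi(y,2t)$ when $|x-y|\le t$. Chebyshev's inequality, Fubini's theorem, and Lemmas 6 and 7 give
$$|T_{j-1}\setminus T_j|\le C_\delta\,\vartheta_j^{-1/2}\frac\varepsilon{t_j}\int_{B_{\rho+t_j}}\xi(y,2t_j)\,dy\le C_{\delta,\sigma}\,\varepsilon\,\vartheta_j^{1/2}M(\rho').$$
Sum over $j$, and use Lemma 7 for the points outside $T_0$. ∎

**Proposition 10.** *Fix $\lambda$ and a compact set $Q\subset B$.*

*(i) We have $\int_Q|\nabla v|\le C$. If $s<1/2$, then, with $C$ independent of $\lambda$,*
$$\limsup_{\varepsilon\to0}\int_Q|\nabla v|\le C\Big(1+\lambda^{1/(2s)}\limsup_{\varepsilon\to0}\|v-\chi_E\|_{L^1(B)}\Big).$$

*(ii) $\displaystyle\lim_{\delta\to0}\limsup_{\varepsilon\to0}\int_{Q\setminus Z_\delta}\big(|\nabla v|+W(v)/\tau\big)=0$.*

*(iii) Let $\ell/\varepsilon\to\infty$ and $\ell^{2s}/\alpha\to0$. If $s=1$, let $\ell/\varepsilon$ grow slowly enough. Then $\bar n=c_0^{-1}\ell\,\nabla(q*\omega_\ell)$ satisfies*
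$$|\bar n|+\ell|\nabla\bar n|\le C,\qquad \int_Q|n-\bar n||\nabla v|\to0 .$$

*(iv) Let $\varphi=\varphi_\varepsilon$ be uniformly bounded and supported in $Q$, with $\varepsilon\|\nabla\varphi\|_\infty\to0$. For every polynomial $p$ and every $b\in C_b(\mathbb R)$,*
$$\int\varphi\,p(n)\,b(v)|\nabla v|=\Big(\int_{-1}^1b\Big)\int\varphi\,p(n)|\nabla q|+o(1).$$
*The same holds with $\varepsilon|\nabla v|^2$ in place of $b(v)|\nabla v|$, with factor $a_\star$. It also holds with $b(v)W(v)/\tau$, with factor $\int b(w)W(w)\,dz$ if $s>1/2$ and factor $0$ otherwise.*

*Proof.* Take $r_0$ with $Q\subset B_{r_0}$. Fix $\delta_0<1/2$ such that $W''(v)\ge c>0$ outside $Z_{\delta_0}$. Let $\chi$ be a cutoff supported in $B_{\rho'}$ and equal to $1$ on $B_{\rho+\kappa/2}$. Differentiate (8) and apply Kato's inequality to $\partial_i(\chi v)$. In $B_{\rho+\kappa/4}$ this gives
$$(\varepsilon^{2s}(-\Delta)^s+c)|\partial_i(\chi v)|\le C\varepsilon^{-1}1_{Z_{\delta_0}}+\tau|\nabla g|+C\varepsilon^{2s}\kappa^{-1-2s}.$$
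Hence, for smooth $0\le\zeta\le1$ supported in that ball,
$$\int\zeta|\nabla v|\le\frac C\varepsilon\int_{Z_{\delta_0}}\zeta+C\varepsilon^{2s}\|(-\Delta)^s\zeta\|_\infty M(\rho')+C\tau+C\varepsilon^{2s}\kappa^{-1-2s}. \tag{12}$$

(i) If $\kappa<\varepsilon^{s/3}$, tameness gives $M(\rho)\le C\kappa^{-3/s}$. Otherwise, (12) gives
$$M(\rho)\le\tfrac14M(\rho')+C\kappa^{-1}+C\varepsilon^{-1}|Z_{\delta_0}\cap B_{\rho+\kappa/4}| .$$
For $s>1/2$ the last term is bounded by the energy.

For $s\le1/2$, apply Lemma 9 with radii $\rho+\kappa/4<\rho'$ and a small fixed $\sigma$. The last term is then at most $\frac14M(\rho')+C\ell^m\mathcal N$, where $\mathcal N$ is the cardinality of a maximal $\ell$-separated subset of $T$. We choose $\ell$ as follows.

* If $s<1/2$, take $\ell=c(\kappa/\lambda)^{1/(2s)}$. At most $C\ell^{-m}$ of the $\mathcal N$ balls of radius $\ell$ meet $\Sigma$. By assertion 2, each of the others carries $\int|v-\chi_E|\ge c\ell^d$. So $\ell^m\mathcal N\le C+C\|v-\chi_E\|_{L^1(B)}/\ell$.
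* If $s=1/2$, the energy bound gives a dyadic $\ell\in[\varepsilon^{2/3},\varepsilon^{1/3}]$ with $\int_B\int_{\ell/2<|h|<\ell}|\delta_hv|^2K\le C$. By assertion 2, each ball contributes at least $c\ell^m$. So $\ell^m\mathcal N\le C$.

In all cases $M(\rho)\le\frac12M(\rho')+C\Xi\kappa^{-3/s}$, where $\Xi=1+\lambda^{1/(2s)}\|v-\chi_E\|_{L^1(B)}$ if $s<1/2$ and $\Xi=1$ otherwise. The standard iteration over radii proves (i). By Lemma 7, we now also have
$$|Z_\delta\cap Q|=O(\varepsilon),\qquad |Z_\delta\cap Q\setminus\mathrm{Reg}_L|=o(\varepsilon). \tag{13}$$

(ii) In (12), take $\zeta$ vanishing on $Z_{\delta_0}$ and equal to $1$ at the points of $Q$ at distance at least $L\varepsilon$ from $Z_{\delta_0}$. These points carry $|\nabla v|$-mass at most $CL^{-2s}+o(1)$.

Now let $x\notin Z_\delta$ lie within $L\varepsilon$ of some $y\in Z_{\delta_0}$. If $\delta$ is small and $L'$ is large, depending on $L$, then $B_{c\varepsilon}(y)\subset Z_{\delta_0/2}\setminus\mathrm{Reg}_{L'}$. By (13), such points $x\in Q$ have measure $o(\varepsilon)$. This treats $|\nabla v|$.

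For the potential term it suffices to prove $\int_Q|W'(v)|\le C\tau$, because $W(v)\le C\delta|W'(v)|$ outside $Z_\delta$. Mollify (8) at scale $\varepsilon$. By (i) and (6), in $L^1(Q)$,
$$\|W'(v)-\omega_\varepsilon*W'(v)\|\le C\varepsilon,\qquad \|\omega_\varepsilon*f[v]\|\le C,\qquad \alpha\|(-\Delta)^s(\omega_\varepsilon*v)\|\le C.$$
For $s<1$ the last bound follows from (2), since second differences of $\omega_\varepsilon*v$ have norm at most $C\min(1,|h|,|h|^2/\varepsilon)$. For $s=1$ it is immediate. As $\varepsilon\le\tau$, the claim follows.

(iii) By assertion 2 of Lemma 9, $|n-\bar n|\le C\sigma$ on $T$. The remaining mass is controlled by (ii) and tameness. For $s=1$, use (13) with $\ell=L\varepsilon$ and let $L\to\infty$ slowly.

(iv) By (ii) and (13), we may assume $b\in C_c(-1,1)$. Then $b-(\int b)\Phi'=\Psi'$ with $\Psi\in C_c^1(-1,1)$. By (iii), the difference of the two sides is
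$$\int\varphi\,p(\bar n)\,\bar n\cdot\nabla\Psi(v)+o(1).$$
This tends to zero after integration by parts, because $\Psi(v)$ is supported on a set of measure $O(\varepsilon)$.

At $L$-regular points, $\big|\varepsilon|\nabla v|-w'(w^{-1}(v))\big|\le1/L$. By (ii) and (13), the other two assertions therefore reduce to the first. For $s\le1/2$ use also $\varepsilon/\tau\to0$. ∎

Let $\nu$ be a weak limit of $|\nabla q|\,dx$ in $B$. By (iv) and Cauchy–Schwarz, every weak limit $\mathfrak f$ of $G|\nabla v|\,dx$ satisfies
$$\mathfrak f(S)\le2\eta\,\nu(S)+\sqrt{a_\star\,\mathfrak g(S)\,\nu(S)}\qquad\text{for all Borel }S\subset B. \tag{14}$$

## 6. The limit varifold for $s\ge1/2$

We use two theorems about an $m$-varifold $V$ with locally bounded first variation.

* **Rectifiability** (Allard [8, 5.5]). If the upper $m$-density is positive $\|V\|$-a.e., then $V$ is rectifiable.
* **Locality** (Menne [9]). If $V$ is integral, its generalized mean curvature agrees $\|V\|$-a.e. on any $C^2$ hypersurface with the mean curvature vector of that hypersurface.

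**Lemma 11.** *Let $\Sigma_j$ be $m$-rectifiable sets of uniformly bounded area in a ball of $\mathbb R^d$. Suppose that, for all $X\in C_c^1$,*
$$\Big|\int_{\Sigma_j}\operatorname{div}_{\Sigma_j}X\Big|\le C\|X\|_\infty+\epsilon_j\|\nabla X\|_\infty,\qquad\epsilon_j\to0 .$$
*Then every varifold limit $V$ of the $\Sigma_j$ is integral.*

*Proof.* *Step 1: a vector field.* Let $O\subset\mathbb R^m$ be bounded and open, and let $S\subset O$ be compact. We construct a smooth gradient field $Y$ with
$$0\le\nabla Y\le I,\qquad |Y|\le C|O|^{1/m},\qquad \operatorname{div}Y\ge1\ \text{ on }S .$$
The Brenier–McCann theorem [12], applied to the transport of $2^m1_O\,dx$ onto a ball, gives a convex $C|O|^{1/m}$-Lipschitz function $b$ with $\det D^2b=2^m$ a.e. in $O$.

Let $\psi$ be the convex envelope of $|x|^2/2-b$, and put $\phi=|x|^2/2-\psi$. Convex envelopes preserve the bound $D^2\le I$, so $0\le D^2\phi\le I$. The function $\phi$ is the infimum of all paraboloids with Hessian $I$ lying above $b$. Hence it inherits the Lipschitz bound of $b$.

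At almost every point of $\{\phi=b\}$ we have $D^2b\le I$. So $\phi>b$ a.e. in $O$. Through each point where $\phi>b$ passes a segment on which $\psi$ is affine. Thus $\Delta\phi\ge1$ a.e. in $O$. Take $Y$ to be a mollification of $\nabla\phi$.

*Step 2: rectifiability.* By Hahn–Banach, the first variation of $\Sigma_j$ has the form $\int X\cdot d\sigma_j+\int\nabla X:dR_j$, with $\|\sigma_j\|\le C$ and $\|R_j\|\to0$. Let $|\sigma_j|\rightharpoonup\sigma$ and $\mu=\|V\|$.

Let $\pi$ be the projection onto $e_i^\perp$, and let $\zeta$ be a cutoff between $B_{r/2}(x)$ and $B_r(x)$. Apply Step 1 to the projection of a compact subset carrying all but $1/j$ of the area of $\Sigma_j\cap\operatorname{supp}\zeta$. If $n$ is the normal of $\Sigma_j$, then
$$\operatorname{div}_{\Sigma_j}(Y\circ\pi)\ge n_i^2\,(\operatorname{div}Y)\circ\pi .$$
Test with $\zeta\,Y\circ\pi$, sum over $i$, and let $j\to\infty$:
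$$\mu(B_{r/2}(x))\le C\mu(B_r(x))^{1/m}\big(\sigma(B_r(x))+r^{-1}\mu(B_r(x))\big).$$
At $\mu$-a.e. $x$ we have $\sigma(B_r)=O(\mu(B_r))$ and $\limsup_{r\to0}\mu(B_{r/2})/\mu(B_r)>0$. So the upper density is positive a.e., and $V$ is rectifiable.

*Step 3: integrality.* Blow up at a point where $V$ has a tangent plane of multiplicity $\Theta$ and $\sigma(B_r)=O(r^m)$. After a diagonal choice, we may assume that $\Sigma_j\to\Theta|\{x_d=0\}|$ and that the first variations are bounded by $o(1)\|X\|_{C^1}$.

Let $k_j(x')$ be the number of points of $\Sigma_j$ on $\{x'\}\times(-1,1)$. The tilt of $\Sigma_j$ tends to zero in $L^1$, and so does its mass away from the plane. By the area formula, $k_j\rightharpoonup\Theta$ as measures on the unit ball of $\mathbb R^m$. Testing with horizontal fields gives $|\int k_j\operatorname{div}Y|\le o(1)\|Y\|_{C^1}$ for $Y$ supported in that ball.

Let $\chi$ be a cutoff in that ball and $z_j=\chi(k_j-\Theta)$. By Arzelà–Ascoli, $\int(k_j-\Theta)\nabla\chi\cdot Y\to0$ uniformly for $\|Y\|_{C^1}\le1$. Subtracting a constant from $Y$, we conclude that
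$$\Big|\int z_j\operatorname{div}Y\Big|\le o(1)\|\nabla Y\|_\infty\qquad\text{for all }Y\in C_c^1(\mathbb R^m;\mathbb R^m).$$
So $\nabla z_j=\operatorname{div}R'_j$ for measures $R'_j$ with $\|R'_j\|\to0$. Apply the weak $(1,1)$ bound for $\Delta^{-1}\operatorname{div}\operatorname{div}$ to mollifications. It gives $|\{|z_j|>t\}|\le C\|R_j'\|/t$. Thus the integer-valued functions $k_j$ converge locally in measure to $\Theta$, and $\Theta$ is an integer. ∎

**Proposition 12.** *Let $s\ge1/2$ and fix $\lambda$. The varifolds with weight $|\nabla q|\,dx$ and planes $n^\perp$ subconverge in $B$ to an integral varifold $V$ with weight $\nu$ and locally bounded first variation. Moreover,*
$$e(v)\,dx\rightharpoonup c_\star\nu,\qquad c_\star\,\delta V(X)=-\lim\int f[v]\nabla v\cdot X. \tag{15}$$

*Proof.* Work in a ball compactly contained in $B$. For $s<1$, put $\ell_i=\alpha^{1/(2s)}|\log\varepsilon|^{i-4}$ for $i=1,2,3$. For $s=1$, take $\ell_3$ as in Proposition 10(iii) and $\ell_2=\sqrt{\varepsilon\ell_3}$. Define $\bar n$ at scale $\ell_3$.

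*The stress tensor.* Let $s<1$, and let $S$ be a matrix field supported in the smaller ball with $|S|+\ell_2|\nabla S|\le C$. With $\hat h=h/|h|$, we claim
$$\frac\alpha4\iint|\delta_hv(x)|^2\,(\hat h\cdot S(x)\hat h)\,K(h)=D\int\frac{\operatorname{tr}S+2s\,n\cdot Sn}{d+2s}\,|\nabla q|+o(1). \tag{16}$$
By (2), the region $|h|>\ell_1$ contributes at most $C\alpha(1+\int_{\ell_1}^1t^{-2s}dt)=o(1)$.

In the remaining region, write one factor $\delta_hv$ as $\int_0^1h\cdot\nabla v(x+th)\,dt$ and translate $x$. Up to $O(\ell_1/\ell_2)$ we obtain $\int I(x)|\nabla v(x)|\,dx$, where
$$I(x)=\frac\alpha4\int_{|h|\le\ell_1}(\hat h\cdot S\hat h)(h\cdot n)\int_0^1[v(x+th)-v(x-th)]\,dt\,K(h)\,dh .$$
By (2), $|I|\le C$. On the set $T$ of Lemma 9, assertion 1 and (2) allow us to replace $v$ in $I(x)$ by its approximating layer, with error $C\sigma$. In polar coordinates the result is
$$\frac{\gamma_{d,s}}4\int_{\mathbb S^m}(\hat h\cdot S\hat h)|\hat h\cdot n|^{2s}\Big\{\alpha\varepsilon^{1-2s}\int_0^{\ell_1|\hat h\cdot n|/\varepsilon}z^{-2s}\int_0^1[w(a+tz)-w(a-tz)]\,dt\,dz\Big\}d\hat h .$$
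The braces converge boundedly to a continuous function $A(a)$, with $A\equiv2$ if $s=1/2$. By the definition of $D$, $\frac{\gamma_{1,s}}2\int Aw'=D$. Also
$$\gamma_{d,s}\int_{\mathbb S^m}\hat h\otimes\hat h\,|\hat h\cdot n|^{2s}\,d\hat h=2\gamma_{1,s}\,\frac{\mathrm{Id}+2s\,n\otimes n}{d+2s}.$$
Proposition 10(ii) and (iv) now prove (16). Taking $S$ scalar and adding the potential term gives $e(v)\,dx\rightharpoonup c_\star\nu$.

Let $X=X_\varepsilon$ be supported in the smaller ball with $\|X\|_{C^1}\le1$, and put $X'=X*\omega_{\ell_2}$. Apply (3) to $X'$, and use (16) with $S=2(\operatorname{div}X')\mathrm{Id}-(d+2s)\nabla X'$. By (1) and Proposition 10(iv),
$$-\int f[v]\nabla v\cdot X'=c_\star\int(\operatorname{div}X'-n\cdot\nabla X'n)|\nabla q|+o(1). \tag{17}$$
For $s=1$, both the energy convergence and (17) follow directly from Proposition 10(iv).

By (6) and (8), the left side of (17) is at most $C\|X\|_\infty$ in absolute value. This proves (15) and the bound on $\delta V$. Since $X_\varepsilon$ was arbitrary, the error in (17) is uniform in $X$.

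*Integrality.* By the coarea formula, choose $t\in(-\frac12,\frac12)$ such that, in the smaller ball, $\Sigma_\varepsilon=\partial^*\{v>t\}$ has bounded area, has inner normal $n$, and satisfies $\int_{\Sigma_\varepsilon}|n-\bar n|\to0$.

We have $\|1_{\{v>t\}}-q\|_{L^1}=O(\varepsilon)$ there. The integration by parts in Proposition 10(iv) therefore gives
$$\int_{\Sigma_\varepsilon}\varphi\,p(n)=\int\varphi\,p(n)|\nabla q|+o(1).$$
So $\Sigma_\varepsilon\to V$, and (17) gives $|\int_{\Sigma_\varepsilon}\operatorname{div}_{\Sigma_\varepsilon}X'|\le C\|X\|_\infty+o(1)$.

It remains to treat $Y=X-X'$, which satisfies $|Y|\le\ell_2$ and $|\nabla Y|\le2$. The compactly supported field with components $\sum_k\partial_k(\bar n_iY_k-Y_i\bar n_k)$ is divergence free, so its flux through $\Sigma_\varepsilon$ vanishes. Its normal component is
$$\operatorname{div}_{\Sigma_\varepsilon}Y+O(|n-\bar n|)+O(\ell_2/\ell_3).$$
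Hence $\int_{\Sigma_\varepsilon}\operatorname{div}_{\Sigma_\varepsilon}Y=o(1)$ uniformly in $X$, and Lemma 11 applies. ∎

## 7. Proof of the lower bound

It remains to prove (7). Fix balls $B'\Subset B\Subset\mathsf B$. It suffices to prove (7) in $B'$.

We replace twice. The first replacement improves the subsolution, and the second detects the curvature. Let $v_\lambda$ be the replacement in $B$ with $\bar u=u$. Comparison with $u$ gives
$$F_\varepsilon(v_\lambda,B)+\frac\lambda2\int_B(\Phi(v_\lambda)-\Phi(u))^2\le C, \tag{18}$$
with $C$ independent of $\lambda$. In particular $|v_\lambda|\to1$ in measure. Along a subsequence, for all $\lambda\in\{1,2,4,\dots\}$,
$$b_\lambda:=\lim_{\varepsilon\to0}\|v_\lambda-\chi_E\|_{L^1(B)}=2\lim_{\varepsilon\to0}\int_B(\Phi(v_\lambda)-\Phi(u))^2\le C/\lambda .$$
By (8), if $\lambda=\lambda(\varepsilon)\to\infty$ slowly enough, then $v_{\lambda(\varepsilon)}$ is again a subsolution in $B$.

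### 7.1. The case $s<1/2$

*First replacement.* We have
$$\min J_{\lambda/2}\le\min J_\lambda-\frac\lambda4\int_B(\Phi(v_\lambda)-\Phi(u))^2,$$
and the minima are bounded. Summing over dyadic $\lambda$ shows that $\lambda b_\lambda\to0$.

For bounded $\phi$ on a ball, the inequality $\|\delta_h\phi\|_1\le\min(2\|\phi\|_1,|h|\,\|D\phi\|)$ gives $[\phi]^2_{H^s}\le C\|\phi\|_1^{1-2s}\|D\phi\|^{2s}$. By Proposition 10(i),
$$\limsup_{\varepsilon\to0}\,[v_\lambda-\chi_E]^2_{H^s(B')}\le C(b_\lambda^{1-2s}+\lambda b_\lambda),$$
and the right side tends to $0$ as $\lambda\to\infty$. For each $\lambda$, the potential energy in $B'$ tends to zero by Proposition 10(iv). Replacing $u$ by $v_{\lambda(\varepsilon)}$, we may therefore assume that $F_\varepsilon(u,B'')\to P(E,B'')$ for every ball $B''\Subset B'$.

*Second replacement.* Take a small ball $B''\Subset B'$ centered on $\Sigma$. Let $v$ be the replacement there, with $\bar u=u$ and a fixed large $\lambda$. Then $v\to\chi_A$ along a subsequence, where $A\supset E$ and $A\setminus E\subset B''$. Minimality and Fatou's lemma give
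$$P(A,B'')+(\lambda/2-2\eta)|A\setminus E|\le P(E,B'').$$
On the other hand, the antisymmetry of $\operatorname{sgn}(\beta(x)-\beta(y))$ gives
$$P(A,B'')-P(E,B'')\ge2\liminf_{t\to0}\int_{A\setminus E}\int_{|x-y|>t}\operatorname{sgn}(\beta(x)-\beta(y))K(x-y)\,dy\,dx\ge-C|A\setminus E| .$$
The last step uses that the level sets of $\beta$ near $\Sigma$ are uniformly $C^2$. So $A=E$ if $\lambda$ is large.

Apply Lemma 9 with a small fixed $\ell$. Since $v\to\chi_E$, assertion 2 forces $|n-N|\le C(\sigma+\ell)$ on $T$ for small $\varepsilon$. By Proposition 10(ii), $\int_Q|n-N||\nabla v|\to0$ for compact $Q\subset B''$. Hence
$$\nu=\lim N\cdot\nabla q\,dx=\mathcal H^m\llcorner\Sigma .$$

By interpolation, $v\to\chi_E$ in $H^s_{\rm loc}(B'')$. So we may pass to the limit in (3). The first variation formula for the fractional perimeter [13, Theorem 6.1] gives
$$\int f[v]\,\varphi\,N\cdot\nabla v\to\int_\Sigma\mathsf H\varphi\qquad\text{for }\varphi\in C_c^1(B'').$$
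By (8), $f[v]\,N\cdot\nabla v\le G|\nabla v|+C\lambda(N\cdot\nabla v)_-$, and the last term tends to zero in $L^1_{\rm loc}$. Thus $\mathsf H\,\mathcal H^m\llcorner\Sigma\le\mathfrak f$ in $B''$. Differentiating (14) gives (7).

### 7.2. The case $s\ge1/2$

*First replacement.* By (15) and (18), the measures $\nu$ associated with the $v_\lambda$ have mass bounded independently of $\lambda$. Use Proposition 10(iv) and replace $u$ by $v_{\lambda(\varepsilon)}$. We may then assume
$$\int_{B'}|\nabla u|\le C,\qquad \lim_{\delta\to0}\limsup_{\varepsilon\to0}\int_{B'\cap\{u>1-\delta\}}\big(|\nabla u|+W(u)/\tau\big)=0. \tag{19}$$
Let $\mu$ be a weak limit of $(e(u)+|\nabla u|)\,dx$ in $B'$. At $\mathcal H^m$-a.e. $x_0\in\Sigma\cap B'$,
$$\mu(B_r(x_0)\setminus\Sigma)=o(r^m),\qquad \mathfrak g(B_r(x_0))=O(r^m).$$
Fix such a point, and take $x_0=0$ and $N(0)=e_d$. We show that, for all small $r$, (7) holds on a subset of $\Sigma\cap B_r$ of measure at least $cr^m$. The Lebesgue density theorem then proves (7). Below, $\varepsilon\to0$ is always taken before $r\to0$.

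*Second replacement.* Choose $C$ so that $O=\{x_d>-Cr^2\}$ contains $\overline E\cap B_{2r}$. Put
$$u^\flat=w\big((x_d+Cr^2)/\varepsilon\big),\qquad \bar u=\max(u,u^\flat).$$
We have $e(\bar u)\le e(u)+e(u^\flat)$. By (19) and (2), $e(\bar u)\to0$ in $L^1_{\rm loc}(O\cap B_{2r})$. Let $v_m$ be the volume of the unit $m$-ball. Since $\alpha\to0$, distant interactions are negligible, and
$$\limsup F_\varepsilon(\bar u,B_r)\le c_\star v_mr^m+\mu(B_{2r}\setminus\Sigma).$$

Let $v$ be the replacement in $B_r$ with this $\bar u$ and with $\lambda=r^{-3/2}$. Let $V$ and $\nu$ be given by Proposition 12. Along a subsequence, $q\to1_A$ in $L^1(B_r)$, with $A\supset E\cap B_r$. Comparison with $\bar u$ yields
$$c_\star\nu(B_r)+\tfrac12r^{-3/2}|A\setminus E|\le c_\star v_mr^m+o(r^m). \tag{20}$$
Here the penalty term of $\bar u$ is $O(\lambda r^{m+2})$, and the terms containing $G$ are $O(r^d)$.

By (20), $|A\setminus E|=o(r^d)$, so $A/r$ converges to the upper half of the unit ball. The measure $\nu-D_d1_A$ is nonnegative. For every cutoff $0\le\zeta\le1$ in $B_r$, its mass is at most $2\big(\nu(B_r)-\int\zeta\,D_d1_A\big)$. Thus (20) gives
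$$(\nu-D_d1_A)(B_r)=o(r^m). \tag{21}$$

*The boundary of $A$ mostly coincides with $\Sigma$.* Put $z=q-\Phi(u)\in[0,1]$. By (8),
$$f[v]\nabla v=G\nabla v-\lambda z\nabla q. \tag{22}$$
Test (15) with $\zeta e_d$, where $\zeta$ is a cutoff between $B_{r/2}$ and $B_r$. By (14) and (20),
$$\lambda\limsup\int\zeta z\,\partial_dq\le Cr^{m-1}.$$
Together with (21), this gives $\limsup\int_{B_{r/2}}z|\nabla q|=o(r^m)$.

Now $z^2\to1_{A\setminus E}$ and $|\nabla z^2|\le2z|\nabla q|+C|\nabla u|$. By lower semicontinuity in the open set $B_{r/2}\setminus\Sigma$,
$$\operatorname{Per}(A,B_{r/2}\setminus\Sigma)\le o(r^m)+C\mu(B_r\setminus\Sigma)=o(r^m).$$
However, $\operatorname{Per}(A,B_{r/2})\ge cr^m$, since $A/r$ converges to a half-ball.

The multiplicity of $V$ on $\partial^*A$ is a positive integer. By (21), it exceeds $1$ only on a set of measure $o(r^m)$. Consequently,
$$S_r=\{x\in\Sigma\cap\partial^*A\cap B_{r/2}:\ V\text{ has multiplicity }1\text{ at }x\}$$
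has measure at least $cr^m$. Since $A\supset E$ in $B_r$, the inner normal of $A$ on $S_r$ is $N$.

*Conclusion.* By (22) and $0\le z\le1$,
$$f[v]\,N\cdot\nabla v\le G|\nabla v|+\lambda\big(|\nabla q|-N\cdot\nabla q\big).$$
The last bracket converges to $\nu-N\cdot D1_A$, which vanishes on $S_r$. By (15) and the locality theorem, the limit of the left side has density $c_\star H=\mathsf H$ a.e. on $S_r$. Differentiating (14) gives (7) a.e. on $S_r$, as required.

### 7.3. Unbounded functions when $s=1$

Let $W=(1-t^2)^2$ and $u_\varepsilon\in W^{2,2}_{\rm loc}(\Omega)$, with $F_\varepsilon+\mathcal W_\varepsilon$ bounded. Put $z=(|u_\varepsilon|-1)_+$ and take $\zeta\in C_c^\infty(\Omega)$. Testing $f[u_\varepsilon]$ with $\zeta^2z\operatorname{sgn}u_\varepsilon$ gives
$$\int\zeta^2\big(\varepsilon|\nabla z|^2+\varepsilon^{-1}z^2\big)\le C\varepsilon\int_\Omega\big(f[u_\varepsilon]^2+z^2\big)\le C\varepsilon^2 .$$
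Let $\Theta$ be smooth with $0\le\Theta'\le1$, with $\Theta(t)=t$ for $|t|\le2$, and with $\Theta'=0$ for $|t|\ge3$. Then $\Theta(u_\varepsilon)\to\chi_E$ with bounded energy, and
$$|f[\Theta(u_\varepsilon)]|\le|f[u_\varepsilon]|+C\big(\varepsilon|\nabla u_\varepsilon|^2+\varepsilon^{-1}\big)1_{\{|u_\varepsilon|>2\}}.$$
The last term has $L^1(\mathsf B)$ norm $O(\varepsilon^2)$.

Now modify $W$ only outside $[-3,3]$, and run Lemma 4 on that interval, starting from $\Theta(u_\varepsilon)$. Its conclusions hold with one change: $g\le g_1+g_2$, where $g_1$ obeys the $L^2$ bound in (6) and $\|g_2\|_1=O(\varepsilon^2)$. Define $\mathfrak g$ using $g_1$. In the proof of (7), $\mathfrak g$ enters only through (14). That inequality is unchanged, because $\int_Qg_2|\nabla v|=O(\varepsilon)$ on compact sets. This completes the proof of Theorem 1. ∎
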